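\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\newtheorem*{conj*}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title{Unipotent primitive elements in linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Platonov and Potapchik conjectured that a complex linear representation of a free group has unipotent image whenever all primitive elements are mapped to unipotent matrices. We disprove this conjecture by means of an explicit $9$-dimensional representation of the free group of rank two over the Eisenstein integers. Its image is Zariski dense in $\SL_9(\C)$. By combining convolution on an elliptic curve with a bound on the length of a compact Lie group, we also obtain counterexamples whose Zariski closures are simple groups of arbitrarily large rank. As an application, for almost all primes $p \equiv 1 \pmod 3$ we find a generating pair of $\SL_9(p)$ on which every primitive word takes a value of order $p$.
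\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

An element of the free group $F_n$ is \emph{primitive} if it belongs to a basis. We call a representation $\rho : F_n \to \GL_d(\C)$, or the corresponding module, \emph{primitively unipotent} if $\rho(w)$ is unipotent for every primitive $w$. By Kolchin's theorem, a linear group all of whose elements are unipotent is unitriangular in a suitable basis. The following conjecture from \cite{PP} asserts that it is enough to test the primitive elements.

\begin{conj*}[Platonov--Potapchik]
If $n \geqs 2$ and $\rho : F_n \to \GL_d(\C)$ is primitively unipotent, then $\rho(F_n)$ is a unipotent group.
\end{conj*}

The problem arose from the study of linear representations of $\Aut(F_n)$, following the theorem of Formanek and Procesi \cite{FP} that this group is not linear for $n \geqs 3$; see \cite{Gel} for a recent account. The conjecture is known when the Jordan blocks of the primitive elements are small \cite{PP}, and for $n=2$ it has been verified in low dimensions (see \cite{ST}, for instance). Avni and Gelander \cite{AG} have recently studied cosets on which the characteristic polynomial is constant. Their paper refers to a 2026 preprint with quantitative results on the conjecture, which we have not seen. The analogous statement for torsion is false: Malestein and Putman \cite{MP} constructed infinite linear quotients of $F_n$ in which every primitive element has finite order (see also \cite{KS} for surface groups). To our knowledge, no counterexample was known in the unipotent case.

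A primitively unipotent image has connected Zariski closure, so one can study it through the connected subgroups of complex simple groups. For this we use the approach of Burness, Liebeck and Shalev \cite{BLS}. They pass between connected reductive subgroups of a complex group and connected subgroups of its compact form $K$, and descend through maximal connected subgroups to compute the \emph{length} $l(K)$, the largest length of a chain of closed connected subgroups. In particular, they show that
\begin{equation}\label{e:length}
l(K) < 3r
\end{equation}
if $K$ is simple of rank $r$ (see \cite[Theorem 1]{BLS} and the remark after it).

To state our first result, let $\eta = e^{\pi i/3}$, so that $\eta^2 = \eta-1$ and $\eta^3=-1$, and put
\begin{equation}\label{e:CS}
C = \begin{pmatrix} 0&0&1 \\ 1&0&-3 \\ 0&1&3 \end{pmatrix}, \quad
S = \begin{pmatrix} 0&0&-\eta \\ \eta&0&3\eta-3 \\ 0&\eta&3 \end{pmatrix}, \quad
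A = 3-C.
\end{equation}
Here and below, a scalar in a matrix expression stands for that multiple of the identity. For $i=1,2,3$, let $f_i$ be the $i$-th block row of the $9 \times 9$ matrix
\begin{equation}\label{e:cartan}
\begin{pmatrix}
2 & A & SA \\
AC & 2 & SAS^{-1} \\
ACS^{-1} & SACS^{-1} & 2
\end{pmatrix},
\end{equation}
let $e_i : \C^3 \to \C^9$ be the inclusion of the $i$-th block of coordinates, and set $r_i = 1-e_if_i$. Since $f_ie_i=2$, each $r_i$ is an involution. Fix a basis $a,b$ of $F_2$ and write $\kappa = ab^{-1}a^{-1}b$.

\begin{theorem}\label{t:main}
Define $\rho_0 : F_2 \to \SL_9(\Z[\eta])$ by $\rho_0(a) = r_1r_2$ and $\rho_0(b) = r_2r_3$.
\begin{itemize}
\item[{\rm (i)}] We have $(\rho_0(w)-1)^5=0$ for every primitive $w \in F_2$.
\item[{\rm (ii)}] Every eigenvalue of $\rho_0(\kappa)$ is equal to $-\eta$, a primitive cube root of unity.
\end{itemize}
In particular, the Platonov--Potapchik conjecture is false.
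\end{theorem}

The proof can be checked by hand, as it reduces to three identities and one determinant involving $3 \times 3$ matrices.

Let us indicate where the example comes from; nothing in this paragraph is needed for the proofs. By \cite{DFG}, the braid group $B_4$ modulo its centre has index two in $\Aut(F_2)$, and the primitive elements correspond to the conjugates of $\sigma_1\sigma_3^{-1}$. As $\sigma_1$ and $\sigma_3$ commute, any representation of $B_4$ with unipotent generators restricts to a primitively unipotent one. We were led to $\rho_0$ by the $9$-dimensional representations of the cubic Hecke algebra of $B_4$ (see \cite{BM,Mar}), whose central characters retain a cube root of unity when all three eigenvalues are specialized to $1$. The matrix \eqref{e:cartan} is a block version of the Gram matrices of triples of reflections used in \cite{DM}, and $C$, $\eta^{-1}S$ form a pair of Levelt companion matrices as in \cite{BH}.

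Our next result shows that the image of $\rho_0$ is as far from unipotent as it can be.

\begin{theorem}\label{t:dense}
The group $\rho_0(F_2)$ is Zariski dense in $\SL_9(\C)$.
\end{theorem}

Further counterexamples can be obtained by composing $\rho_0$ with representations of $\SL_9(\C)$, and one might hope to rescue the conjecture by excluding finitely many simple groups. This is not possible.

\begin{theorem}\label{t:rank}
For every integer $r$, there exist a simple algebraic group $G$ over $\C$ of rank greater than $r$ and a homomorphism $F_2 \to G$ with Zariski dense image that maps every primitive element to a unipotent element.
\end{theorem}

Theorem \ref{t:dense} uses the description of maximal connected subgroups in \cite{BLS}, while Theorem \ref{t:rank} relies on \eqref{e:length} and on the decomposition theorem for semisimple perverse sheaves. We also record a consequence for finite groups.

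\begin{corol}\label{c:finite}
For all but finitely many primes $p \equiv 1 \pmod 3$, there is an epimorphism $F_2 \to \SL_9(p)$ that maps every primitive element to an element of order $p$.
\end{corol}

We do not know whether $9$ is the least dimension of a counterexample, and we do not decide the restriction of the conjecture to $n \geqs 3$. The following observation shows that none of our examples extends to a primitively unipotent representation of $F_3$. It is an argument about cosets with constant characteristic polynomial, the subject of \cite{AG}, and we do not claim it as new.

\begin{propos}\label{p:factor}
If $\rho : F_n \to \GL_d(\C)$ is primitively unipotent, then every proper free factor of $F_n$ has unipotent image.
\end{propos}

Section \ref{s:sub} contains two lemmas on subgroups of simple groups. In Section \ref{s:prel} we collect the facts we need on primitive elements, verify the matrix identities, and set up the convolution. The results stated above are then proved in Section \ref{s:proofs}.

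\section{Subgroups of simple groups}\label{s:sub}

Subgroups of algebraic groups are taken to be Zariski closed in this section. If $X$ is a linear map or a linear group on a space $L$, then $L^X$ denotes its fixed space.

\begin{lem}\label{l:sl9}
Let $H$ be a proper connected subgroup of $\SL_9(\C)$ acting irreducibly on $\C^9$. Then $H$ is conjugate to a subgroup of ${\rm SO}_9(\C)$ or of $\SL_3(\C) \otimes \SL_3(\C)$.
\end{lem}

\begin{proof}
Being irreducible, $H$ is reductive, so it lies in a subgroup $M$ that is maximal among the proper connected reductive subgroups. By \cite[Corollary 2.2 and Proposition 2.3]{BLS}, such a subgroup is reducible, or a tensor product subgroup, or a classical group on $\C^9$, or some other simple group acting irreducibly. Here $M$ is irreducible, and the second and third cases give the two groups in the statement. Apart from the natural modules for $A_8$ (and its dual) and $B_4$, the only $9$-dimensional irreducible module for a simple group is the eighth symmetric power for $A_1$ (see \cite{Lub}). This module is orthogonal.
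\end{proof}

The next lemma says that an element with a very large fixed space can only occur in a group of large rank. Counting the conjugates needed to generate a group is a standard route to such estimates (compare \cite{GS}); we obtain the count from \eqref{e:length}.

\begin{lem}\label{l:fixed}
Let $H \leqs \SL(L)$ be connected, semisimple and irreducible. Suppose $c \in H$ is not a scalar, and put $\nu = {\rm rank}(c-1)$. Then $H$ has a simple factor whose rank $r$ satisfies $\dim L < 12r\nu$.
\end{lem}

\begin{proof}
By Schur's lemma, $c$ is not central, so it fails to centralize some simple factor $H_0$. As $H_0$ is a nontrivial normal subgroup, we have $L^{H_0}=0$.

For $g \in H_0$, the element $h_g = cgc^{-1}g^{-1}$ lies in $H_0$ and fixes $L^c \cap gL^c$, a subspace of codimension at most $2\nu$. Suppose every $h_g$ has finite order. Then the characteristic polynomial of $h_g$ takes only countably many values, so it is constant on the connected group $H_0$. Thus each $h_g$ is unipotent of finite order, hence trivial, contrary to the choice of $H_0$.

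So some $h_g$ has infinite order, and the Zariski closure of $\langle h_g \rangle$ contains a $1$-dimensional connected subgroup $U$, with ${\rm codim}\, L^U \leqs 2\nu$. If $U$ is not a torus, then it is unipotent. In that case the Jacobson--Morozov theorem places it in a subgroup of $H_0$ of type $A_1$, which is generated by $U$ and one conjugate of $U$. In either case, $H_0$ contains a circle group $T$ with ${\rm codim}\, L^T \leqs 4\nu$.

Let $K$ be a maximal compact subgroup of $H_0$ containing $T$. This is a compact simple Lie group of the same rank $r$ as $H_0$, and it is Zariski dense in $H_0$. A proper closed connected subgroup of $K$ cannot contain all the $K$-conjugates of $T$. By adjoining one conjugate at a time and taking closures, we therefore obtain a chain of closed connected subgroups
\[
1 < T = K_1 < K_2 < \cdots < K_t = K,
\]
where $K_i$ is topologically generated by $i$ conjugates of $T$. Now $t \leqs l(K) < 3r$ by \eqref{e:length}, and $L^K = 0$, so $\dim L \leqs 4\nu t < 12 r \nu$.
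\end{proof}

\section{Primitive elements: preliminary results}\label{s:prel}

Recall Nielsen's theorem that the kernel of the natural map $\Aut(F_2) \to \GL_2(\Z)$ consists of the inner automorphisms (see \cite[Proposition I.4.5]{LS}).

\begin{lem}\label{l:nielsen}
Let $\rho : F_2 \to \GL_d(\C)$, and put $x = \rho(a)$ and $y=\rho(b)$. Suppose that both $(x,x^{-1}y)$ and $((xy)^{-1},x)$ are simultaneously conjugate to $(x,y)$ in $\GL_d(\C)$. Then $\rho(w)$ is conjugate to $x$ for every primitive $w$.
\end{lem}

\begin{proof}
The automorphisms $\varphi$ for which $\rho \circ \varphi$ is conjugate to $\rho$ form a subgroup $\Gamma$ of $\Aut(F_2)$ containing the inner automorphisms. By hypothesis, the image of $\Gamma$ in $\GL_2(\Z)$ contains
\[
\begin{pmatrix} 1&-1 \\ 0&1 \end{pmatrix}
\quad \mbox{and} \quad
\begin{pmatrix} 1&-1 \\ 0&1 \end{pmatrix}\begin{pmatrix} -1&1 \\ -1&0 \end{pmatrix} = \begin{pmatrix} 0&1 \\ -1&0 \end{pmatrix},
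\]
which generate $\SL_2(\Z)$. So $\Gamma$ contains every automorphism of determinant $1$. If $w,w'$ is a basis of $F_2$, then one of the two automorphisms $(a,b) \mapsto (w,(w')^{\pm 1})$ has determinant $1$, and the result follows.
\end{proof}

\begin{lem}\label{l:conn}
If $\rho : F_n \to \GL_d(\C)$ is primitively unipotent, then the Zariski closure $H$ of its image is a connected subgroup of $\SL_d(\C)$. If $\rho$ is also irreducible, then $H$ is semisimple (or trivial).
\end{lem}

\begin{proof}
In characteristic zero, a unipotent element lies in the identity component of any algebraic group containing it. This gives the first assertion. An irreducible connected subgroup of $\SL_d(\C)$ is reductive with finite centre.
\end{proof}

\begin{lem}\label{l:three}
Let $u,v \in \SL_3(\C)$ be unipotent, and suppose that $u^kv$ has a single eigenvalue for each $k \in \Z$. Then $\tr(uv^{-1}u^{-1}v)=3$.
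\end{lem}

\begin{proof}
The function $\tr(u^kv)$ is a polynomial in $k$, and each of its values is $3$ times a cube root of unity. It is therefore constant, so every $u^kv$ is unipotent. Thus $u$, $v$, $uv$, $uv^{-1}$ and their inverses all have trace $3$.

By \cite{Law}, for any pair in $\SL_3(\C)$ the traces of the commutator and of its inverse are the roots of a monic quadratic whose coefficients are fixed polynomials in these eight traces. Comparison with the pair $(1,1)$ shows that both roots are $3$ in our case.
\end{proof}

We now turn to the matrices in \eqref{e:CS}. Both $C$ and $S$ have determinant $1$, and $(C-1)^3=0$. Put $B = C^{-1}$ and $P=SB$, and note that $A$, $B$ and $C$ commute.

\begin{lem}\label{l:ident}
The following hold.
\begin{itemize}
\item[{\rm (i)}] $P^2 = \eta^2$. Equivalently, $SBS = \eta^2C$ and $CS^{-1} = \eta^{-2}P$.
\item[{\rm (ii)}] $SASA - ASB = S^2AS$.
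\item[{\rm (iii)}] $ASAS - BSA = SAS^2$.
\item[{\rm (iv)}] $\det(\lambda^3 - \lambda^2SA + \lambda AP - \eta^2) = (\lambda^3-1)(\lambda^2-\lambda+1)^3$.
\end{itemize}
\end{lem}

\begin{proof}
Using $\eta^2=\eta-1$, we calculate
\[
A = \begin{pmatrix} 3&0&-1 \\ -1&3&3 \\ 0&-1&0 \end{pmatrix}, \quad
B = \begin{pmatrix} 3&1&0 \\ -3&0&1 \\ 1&0&0 \end{pmatrix}, \quad
P = \begin{pmatrix} -\eta&0&0 \\ 6\eta-3&\eta&0 \\ 3-3\eta&0&\eta \end{pmatrix},
\]
which gives (i). Next,
\[
SA = \begin{pmatrix} 0&\eta&0 \\ 3\eta&3-3\eta&-\eta \\ -\eta&3\eta-3&3\eta \end{pmatrix}, \quad
AP = ASB = \begin{pmatrix} -3&0&-\eta \\ 10\eta&3\eta&3\eta \\ 3-6\eta&-\eta&0 \end{pmatrix},
\]
\[
SAS = \begin{pmatrix} \eta-1&0&-3 \\ 3&1-\eta&3\eta+3 \\ -3&3\eta-3&\eta-1 \end{pmatrix}.
\]
It follows that both sides of (ii), and both sides of (iii), are equal respectively to
\[
\begin{pmatrix} 3\eta&3&1 \\ 8-9\eta&-9\eta&-6\eta \\ 3\eta-9&9\eta-8&9\eta-6 \end{pmatrix}
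\quad \mbox{and} \quad
\begin{pmatrix} 0&-3\eta&-8 \\ 1&6\eta-3&9\eta+9 \\ -3&-1&-3\eta-3 \end{pmatrix}.
\]
For (iv), expand the determinant along its first row $(\lambda^3-3\lambda-\eta^2,\, -\eta\lambda^2,\, -\eta\lambda)$. The three terms are
\begin{align*}
& \lambda^9 - 3\lambda^8 + (3+3\eta)\lambda^7 + (11-11\eta)\lambda^6 - 27\lambda^5 + (9+24\eta)\lambda^4 \\
& \qquad + (9-20\eta)\lambda^3 + (6\eta-9)\lambda^2 + 3\lambda - 1, \\
& (3-3\eta)\lambda^7 + (10\eta-18)\lambda^6 + (30-3\eta)\lambda^5 - (9+12\eta)\lambda^4 + 10\eta\lambda^3, \\
& (\eta-1)\lambda^6 + (6+3\eta)\lambda^5 - (9+12\eta)\lambda^4 + (10\eta-1)\lambda^3 + (3-6\eta)\lambda^2.
\end{align*}
Their sum is
\[
\lambda^9-3\lambda^8+6\lambda^7-8\lambda^6+9\lambda^5-9\lambda^4+8\lambda^3-6\lambda^2+3\lambda-1 = (\lambda^3-1)(\lambda^2-\lambda+1)^3. \qedhere
\]
\end{proof}

Our last lemma produces new primitively unipotent modules from old ones. The tool is convolution of perverse sheaves, as developed by Katz \cite{Katz} on the line and by Kr\"amer and Weissauer \cite{KW} on abelian varieties. We use the following theorem of Mochizuki \cite{Moc}: the derived direct image of a semisimple perverse sheaf under a morphism of smooth complex projective varieties is a direct sum of shifts of simple perverse sheaves.

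For an $F_2$-module $L$, let $\nu(L)$ be the rank of $\kappa-1$ on $L$. If $L$ is nontrivial, irreducible and primitively unipotent, then $\nu(L)>0$. Indeed, otherwise $F_2$ would act through its abelianization, so $L$ would be $1$-dimensional and hence trivial.

\begin{lem}\label{l:conv}
Let $L$ and $V$ be nontrivial irreducible primitively unipotent $F_2$-modules, and assume that $V^{\kappa}=0$. Then there is a nontrivial irreducible primitively unipotent module $L'$ such that
\[
\frac{\dim L'}{\nu(L')} \geqs \frac{\dim L}{\nu(L)}+1.
\]
\end{lem}

\begin{proof}
Write $m = \dim L$ and $d = \dim V = \nu(V)$. Let $E$ be a complex elliptic curve, put $E^* = E \setminus \{0\}$, and let $j : E^* \to E$ be the inclusion. Identify $\pi_1(E^*)$ with $F_2$ in the usual way, so that $F_2$-modules are local systems on $E^*$ and a small loop around $0$ is conjugate to $\kappa^{\pm 1}$. By Nielsen's theorem, the conjugacy classes of primitive elements are those represented by simple closed geodesics of the flat torus $E$ that miss $0$.

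For any local system $M$ on $E^*$ we have $\chi(E,j_*M) = -\nu(M)$. Moreover, $H^0(E,j_*M)$ and $H^2(E,j_*M)$ are the invariants and the coinvariants of $F_2$ on $M$. So if $M$ is nontrivial and irreducible, then the cohomology of $j_*M[1]$ is concentrated in degree $0$ and has dimension $\nu(M)$.

Let $s : E \times E \to E$ be addition, and put
\[
\mathcal{K} = Rs_*(j_*L[1] \boxtimes j_*V[1]).
\]
The stalk of $\mathcal{K}$ at $p \in E^*$ is $R\Gamma(E,\mathcal{F}_p)[2]$, where $\mathcal{F}_p$ is the tensor product of $j_*L$ with the pullback of $j_*V$ under $z \mapsto p-z$. The local monodromy of $\mathcal{F}_p$ at $p$ does not have $1$ as an eigenvalue, so $H^0(E,\mathcal{F}_p)$ and $H^2(E,\mathcal{F}_p)$ vanish. The family is topologically locally trivial over $E^*$. Hence $\mathcal{K}|_{E^*} = N[1]$ for a local system $N$, and
\begin{equation}\label{e:dimN}
\dim N = -\chi(E,\mathcal{F}_p) = 2md - (m-\nu(L))d = d(m+\nu(L)).
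\end{equation}

The perverse sheaf $j_*L[1] \boxtimes j_*V[1]$ is simple. By Mochizuki's theorem, $N = \bigoplus_i N_i$ with each $N_i$ irreducible, and $\bigoplus_i j_*N_i[1]$ is a direct summand of $\mathcal{K}$. By the K\"unneth formula, the cohomology of $\mathcal{K}$ is concentrated in degree $0$ and has dimension $d\,\nu(L)$. Therefore no $N_i$ is trivial, and
\begin{equation}\label{e:nuN}
\sum_i \nu(N_i) \leqs d\,\nu(L).
\end{equation}

\medskip
\noindent \emph{Claim.} $N$ is primitively unipotent.
\medskip

Given a primitive conjugacy class, we can choose a group isomorphism $E \cong (\R/\Z)^2$ in which it is represented by the loop $p(t) = (t,\frac{1}{2})$, where $t \in S^1 = \R/\Z$. Define $q : E \times S^1 \to E$ by $q(z,t) = p(t)-z$. Let ${\rm pr}$ and $\pi$ be the projections of $E \times S^1$ to $E$ and $S^1$, and put
\[
\mathcal{F} = {\rm pr}^*j_*L \otimes q^*j_*V.
\]
By proper base change, the restriction of $N$ to the loop is $R^1\pi_*\mathcal{F}$. Cover $E$ by the open annuli
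\[
U_0 = \{(z_1,z_2) : z_2 \ne \tfrac{1}{2}\}, \quad U_1 = \{(z_1,z_2) : z_2 \ne 0\}.
\]
The core of $U_1 \subset E^*$ is primitive, so on $U_1$ both $L$ and $V$ are successive extensions of constant sheaves of rank one.

Now $q$ maps $U_0 \times S^1$ into $U_1$. Thus on $U_0 \times S^1$ the sheaf $\mathcal{F}$ is a successive extension of copies of ${\rm pr}^*j_*L$, whose higher direct images on $S^1$ are constant. Hence the higher direct images of $\mathcal{F}|_{U_0 \times S^1}$ are local systems with unipotent monodromy. The same argument applies to $(U_0 \cap U_1) \times S^1$. It also applies to $U_1 \times S^1$, because the homeomorphism $(z,t) \mapsto (q(z,t),t)$ over $S^1$ carries this set to $U_0 \times S^1$ and interchanges the roles of $L$ and $V$. The Mayer--Vietoris sequence now shows that $R^1\pi_*\mathcal{F}$ has unipotent monodromy, proving the claim.

In particular, each $N_i$ is primitively unipotent, so $\nu(N_i)>0$. By \eqref{e:dimN} and \eqref{e:nuN}, at least one of the $N_i$ satisfies the required inequality.
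\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:main}}

Put $x = r_1r_2$ and $y = r_2r_3$. Each $r_i$ has entries in $\Z[\eta]$ and determinant $-1$, so $x,y \in \SL_9(\Z[\eta])$.

\begin{lem}\label{l:x}
We have $(x-1)^5=0$.
\end{lem}

\begin{proof}
The image of $x-1$ is contained in the invariant subspace $W = e_1\C^3 \oplus e_2\C^3$, on which $x$ acts as
\[
\begin{pmatrix} -1&-A \\ 0&1 \end{pmatrix}\begin{pmatrix} 1&0 \\ -AC&-1 \end{pmatrix} = \begin{pmatrix} A^2C-1&A \\ -AC&-1 \end{pmatrix}.
\]
Over the commutative ring $\Z[C]$, this matrix has determinant $1$ and trace $A^2C-2$. So on $W$ we have
\[
(x-1)^2 = (A^2C-4)x = (C-1)^2(C-4)x.
\]
Since $(C-1)^3=0$, it follows that $(x-1)^4$ vanishes on $W$.
\end{proof}

Consider the invertible block matrices
\[
\theta = \begin{pmatrix} 0&P&0 \\ 0&0&P \\ 1&0&0 \end{pmatrix}, \quad
\tau = \begin{pmatrix} 0&-B&0 \\ 1&A&0 \\ 0&0&S \end{pmatrix}.
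\]

\begin{lem}\label{l:moves}
The map $g \mapsto \theta g \theta^{-1}$ sends $(r_1,r_2,r_3)$ to $(r_3,r_1,r_2)$, and the map $g \mapsto \tau g \tau^{-1}$ sends $(r_1,r_2,r_3)$ to $(r_2,r_2r_1r_2,r_3)$.
\end{lem}

\begin{proof}
We use the following remark. If $g \in \GL_9(\C)$ and $h \in \GL_3(\C)$ satisfy $ge = e'h$ and $f'g = hf$, then $g(1-ef)g^{-1} = 1-e'f'$.

We have $\theta e_1 = e_3$, $\theta e_2 = e_1P$ and $\theta e_3 = e_2P$. By Lemma \ref{l:ident}(i),
\[
PSAS^{-1} = \eta^2 CAS^{-1} = AP, \quad PSACS^{-1} = \eta^2 CACS^{-1} = ACP.
\]
Together with $PAC = SA$ and $CS^{-1}P=1$, this gives
\begin{align*}
f_3\theta & = (2,\, A,\, SA) = f_1, \\
f_1\theta & = (SA,\, 2P,\, AP) = Pf_2, \\
f_2\theta & = (SAS^{-1},\, ACP,\, 2P) = Pf_3.
\end{align*}
The first assertion follows.

Next, $\tau e_1 = e_2$ and $f_2\tau = (2,A,SA) = f_1$, so $\tau r_1\tau^{-1} = r_2$.

We also have $\tau e_3 = e_3S$. By Lemma \ref{l:ident}(i), $f_3 = (\eta^{-2}ASB,\, \eta^{-2}SASB,\, 2)$, so Lemma \ref{l:ident}(ii) yields
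\[
f_3\tau = (\eta^{-2}SASB,\; \eta^{-2}(SASA-ASB)B,\; 2S) = Sf_3.
\]
Hence $\tau r_3\tau^{-1} = r_3$.

Finally, $r_2e_1 = e_1-e_2AC$, and thus $\tau e_2 = (r_2e_1)(-B)$. By Lemma \ref{l:ident}(iii),
\[
f_1\tau = (A,\; A^2-2B,\; SAS) = Af_1 - Bf_2.
\]
Therefore $(f_1r_2)\tau = (f_1-Af_2)\tau = -Bf_2$, and we conclude that
\[
\tau r_2\tau^{-1} = 1-r_2e_1f_1r_2 = r_2r_1r_2. \qedhere
\]
\end{proof}

By Lemma \ref{l:moves}, conjugation by $\tau$ sends $(x,y)$ to $(x,x^{-1}y)$, and conjugation by $\theta$ sends $(x,y)$ to $((xy)^{-1},x)$. Part (i) of the theorem now follows from Lemmas \ref{l:nielsen} and \ref{l:x}.

For part (ii), observe that $\rho_0(\kappa) = xy^{-1}x^{-1}y = (r_1r_2r_3)^2$. Set
\[
D = -\theta r_1 = \begin{pmatrix} 0&-P&0 \\ 0&0&-P \\ 1&A&SA \end{pmatrix}.
\]
We have $r_2 = \theta^{-1}r_1\theta$ and $r_3 = \theta^{-2}r_1\theta^2$ by Lemma \ref{l:moves}, and $\theta^3 = \eta^2$ by Lemma \ref{l:ident}(i). Hence
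\[
r_1r_2r_3 = (r_1\theta^{-1})^3\theta^3 = -\eta^2D^{-3},
\]
and so $\rho_0(\kappa) = -\eta D^{-6}$. Taking the Schur complement of the upper left $6 \times 6$ block of $\lambda-D$, we get
\[
\det(\lambda-D) = \det(\lambda^3-\lambda^2SA+\lambda AP-P^2).
\]
By parts (i) and (iv) of Lemma \ref{l:ident}, every eigenvalue of $D$ is a sixth root of unity. Thus $D^6$ is unipotent, which proves (ii).

\subsection{Proof of Theorem \ref{t:dense}}

Let $H$ be the Zariski closure of $\rho_0(F_2)$, which is connected by Lemma \ref{l:conn}, and put $\omega=-\eta$.

We first show that $H$ is irreducible. On a composition factor of dimension $k$, the commutator $\rho_0(\kappa)$ has determinant $\omega^k$, so $k$ is divisible by $3$. If $H$ is reducible, then some composition factor has dimension $3$. This factor is primitively unipotent and the elements $a^kb$ are primitive, so $\kappa$ has trace $3$ on it by Lemma \ref{l:three}. But its trace is $3\omega$ by Theorem \ref{t:main}(ii), a contradiction.

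Suppose $H \ne \SL_9(\C)$, and apply Lemma \ref{l:sl9}. The eigenvalues of $\rho_0(\kappa)$ are not closed under inversion, so $H$ is not orthogonal. We may therefore assume that
\[
x = u_1 \otimes u_2, \quad y = v_1 \otimes v_2,
\]
with $u_i,v_i \in \SL_3(\C)$. If a tensor product of two matrices is unipotent, then each factor has a single eigenvalue. After rescaling by cube roots of unity, we may thus take the $u_i$ and $v_i$ to be unipotent. For the same reason, each $u_i^kv_i$ has a single eigenvalue. Lemma \ref{l:three} now gives $\tr\,\rho_0(\kappa) = 3 \cdot 3$, whereas this trace is $9\omega$. This contradiction completes the proof.

\subsection{Proof of Theorem \ref{t:rank}}

We may assume $r \geqs 1$. Let $V$ be the module afforded by $\rho_0$. By Theorems \ref{t:main} and \ref{t:dense}, it is irreducible and primitively unipotent, with $V^{\kappa}=0$. Starting from $L=V$ and applying Lemma \ref{l:conv} repeatedly, we obtain a nontrivial irreducible primitively unipotent module $L$ with
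\[
\dim L \geqs 12r\,\nu(L) > 0.
\]
Let $H$ be the Zariski closure of the image of $F_2$ in $\GL(L)$. It is connected and semisimple by Lemma \ref{l:conn}. The image of $\kappa$ is not a scalar, since $0<\nu(L)<\dim L$. By Lemma \ref{l:fixed}, $H$ has a simple factor of rank greater than $r$.

Let $G$ be the corresponding simple factor of the adjoint group $H/Z(H)$. The projection $H \to G$ is surjective and preserves unipotency, so the composite map $F_2 \to G$ has the required properties.

\subsection{Proof of Corollary \ref{c:finite}}

We use strong approximation \cite{W} in the following form (see also \cite[Section 2.1]{CV}). If $\mathcal{O}$ is the ring of integers of a number field, and a finitely generated subgroup of $\SL_d(\mathcal{O})$ is Zariski dense in $\SL_d(\C)$, then this subgroup maps onto $\SL_d(\mathcal{O}/\mathfrak{p})$ for all but finitely many primes $\mathfrak{p}$ of degree one.

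Every prime $p \equiv 1 \pmod 3$ lies below a prime of degree one in $\Z[\eta]$. So by Theorem \ref{t:dense}, reducing $\rho_0$ gives an epimorphism $F_2 \to \SL_9(p)$ for almost all such $p$. Since $p>5$, Theorem \ref{t:main}(i) shows that the image of a primitive element has order dividing $p$. This image is nontrivial because $\SL_9(p)$ is not cyclic.

\subsection{Proof of Proposition \ref{p:factor}}

It suffices to consider a decomposition $F_n = F * \langle z \rangle$. Let $H$ be the Zariski closure of $\rho(F)$, which is connected by Lemma \ref{l:conn}. The element $zw$ is primitive for every $w \in F$, so the coset $\rho(z)H$ consists of unipotent matrices.

Suppose $H$ is not solvable. Then there is a nontrivial continuous homomorphism $\phi : {\rm SU}_2 \to H$. The maps
\[
h \mapsto 1+t(\rho(z)\phi(h)-1) \qquad (0 \leqs t \leqs 1)
\]
take values in $\GL_d(\C)$, so $h \mapsto \rho(z)\phi(h)$ is null-homotopic there. As $\GL_d(\C)$ is connected, so is $\phi$. This is impossible, since the class of $\phi$ in $\pi_3(\GL_d(\C)) \cong \Z$ is its Dynkin index, which is nonzero.

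Thus $H$ is connected and solvable, and hence triangularizable by the Lie--Kolchin theorem. Since $\rho(F)$ is generated by unipotent matrices, it is unipotent.

\end{document}
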